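# Every Kármán vortex street with small cores is nonlinearly unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the stability problem for the classical staggered vortex street with small cores in the two-dimensional Euler equations. The cores may be patches or smooth monotone vortices. For each small core size, exactly one spacing ratio is linearly stable, and no ratio is nonlinearly stable. At the linearly stable ratio, the instability comes from a 2:1 resonance between waves of opposite energy. It displaces the vortices by a distance independent of the core size.

## 1. Introduction

### Previous results

Von Kármán showed that a staggered street of point vortices, of width $h$ and period $l$, is linearly stable only when $\cosh(\pi h/l)=\sqrt2$ [1, §156]. Schmieden, Kochin and Domm [2] showed that this point-vortex street is nonlinearly unstable to period-doubling perturbations.

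For finite cores, Saffman and Schatzman [3] found numerically an interval of stable ratios. Later formal and numerical work allowing all wavelengths [4] indicated that only one ratio is linearly stable. Jiménez and MacKay [5] explained this by Hamiltonian genericity arguments.

Streets with small cores were constructed rigorously by García [6] and by Cao, Qin, Zhan and Zou [7]. The strongest stability result I know is due to Jeong, Qin and Woo [8]. They prove that energy-maximizing patch streets are orbitally stable under perturbations *with the period of the street*, as long as the vertical support stays suitably bounded. For finitely many small patches in a bounded domain, Long, Wang and Zeng [9] relate linear stability to that of point vortices.

I know of no previous proof, for the Euler equations, of von Kármán's criterion or of instability at the exceptional ratio. We prove both. The classical nonlinear argument uses a collision of two frequencies exactly at period doubling, which finite cores need not preserve. We use a different resonance, which does persist.

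### Setting

Identify $\mathbb R^2$ with $\mathbb C$. Let $\mathsf c$ denote conjugation, and write $y=\rho e^{i\vartheta}$ in the unit disc $\mathbb B$. Fix a radial, nonnegative, nonincreasing $\omega_0\in C^\infty(\overline{\mathbb B})$ of integral one, extended by zero. Both the patch $\omega_0=1/\pi$ and smooth bumps are allowed. Define measures $\mu$ and $m\ge0$ by
$$d\mu=\omega_0\,dy,\qquad \nabla\omega_0=-y\,m .$$
Thus $m$ is a smooth density on $\mathbb B$ plus a multiple of arclength on $\partial\mathbb B$.

Given embeddings $X_n:\overline{\mathbb B}\to\mathbb C$, $n\in\mathbb Z$, the $n$th vortex is the image of $2\pi(-1)^n\mu$ under $\mathsf c^n(n+ih/2+X_n)$. Its centre of vorticity is denoted $Z_n$. Put $a_j=-j$ for even $j$ and $a_j=-j+ih$ for odd $j$. The Euler equations become
$$\partial_tX_n+\varepsilon^{-2}\Omega_n\partial_\vartheta X_n=\mathcal U_n(X),\qquad
\overline{\mathcal U_n}(y)=-i\sum_j(-1)^j\!\int\!\frac{d\mu(y')}{a_j+X_n(y)-\mathsf c^jX_{n+j}(y')}.\tag{1.1}$$
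Sums are taken symmetrically. The real functions $\Omega_n(t,\rho)$ are arbitrary, since they only relabel particles along circles.

The period is $2$, so von Kármán's width $h_0$ satisfies $\cosh(\pi h_0/2)=\sqrt2$. Fix $h_1\ge1$ and an integer $k\ge3$. Constants depend only on $\omega_0,h_1,k$.

For small $\varepsilon$ and $h\in[0,h_1]$, Section 3 constructs **the street** with profile $\omega_0$ and core size $\varepsilon$:
$$X_n=Ut+\varepsilon\Phi_*,\qquad U\in\mathbb R,\quad \Phi_*=y+O(\varepsilon^2),\quad \det D\Phi_*=1.$$

Write an infinitesimal displacement as $\xi_n=e_n+\varepsilon D\Phi_*\eta_n$, with $e_n=\int\xi_n\,d\mu$. It is *isovortical* if $\operatorname{div}\eta_n=0$. The change of vorticity is then determined by $W=(e,q)$, where $q_n=y\cdot\eta_n$. Set
$$(\mathcal De)_n=e_n-\bar e_{n+1},\qquad \|W\|^2=\sum_n\Big(|(\mathcal De)_n|^2+\int q_n^2\,dm\Big).$$
This measures the relative displacement of neighbouring vortices and the deformation of the cores.

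### Results

There are $\varepsilon_0,c,C>0$ such that the following hold for $0<\varepsilon<\varepsilon_0$ and $h\in[0,h_1]$.

**Theorem 1 (one linearly stable ratio).** There is a width $h_*(\varepsilon)=h_0+O(\varepsilon^4)$ with these properties.

(a) If $h=h_*$, every isovortical solution of the linearized Euler equations with $\xi(0)\in\ell^2H^k$ satisfies $\|W(t)\|\le C\|W(0)\|$ for all $t\in\mathbb R$.

(b) If $h\ne h_*$, there is an isovortical Bloch mode with growth rate at least $c|h-h_*|$.

**Theorem 2 (no nonlinearly stable ratio).** Let $\delta_0=c$ if $h=h_*$, and $\delta_0=c|h-h_*|$ otherwise. There is an Euler solution on $-\infty<t\le0$, with $\det DX_n=\varepsilon^2$, such that
$$\sup_n\|X_n(t)-Ut-\varepsilon\Phi_*\|_{H^k(\mathbb B)}\to0\qquad(t\to-\infty),\tag{1.2}$$
while any four consecutive integers include an $n$ with
$$|Z_{n+2}(0)-2Z_n(0)+Z_{n-2}(0)|\ge\delta_0.\tag{1.3}$$
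There are also spatially periodic solutions, whose periods are multiples of $2$, that start arbitrarily close to the street in the norm (1.2) and later satisfy (1.3).

The left side of (1.3) vanishes for any two equally spaced straight rows. So the instability is not a drift along a family of streets.

The proof constructs a nearly invariant slow manifold (Section 3) and shows that its trajectories are shadowed by Euler solutions for infinite time (Sections 4–5). Section 6 finds the escaping trajectories.

I borrow several general ideas: explosive resonance [10], high-order truncation in slow–fast systems [11], Arnold's energy for a radial vortex [12], and the correction of accurate approximate solutions [13].

We use the standard transmission estimates [14]. For an integer $l\geq0$ and a bounded $C^{l+3}$ domain $O$, the logarithmic potential maps densities in $H^l(O)$, and single layers in $H^{l+1/2}(\partial O)$, to functions locally of class $H^{l+2}$ up to the boundary on each side.

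## 2. A resonance of the point-vortex street

Point vortices at $X_n=z_n$ satisfy $\dot z=V_0$, where
$$\overline{V_{0,n}}=-i\sum_{j\ne0}(-1)^jR_j^{-1},\qquad R_j=a_j+z_n-\mathsf c^jz_{n+j}.$$
Put $\zeta=-iz$ and $b_j=-ia_j$. Let $\delta_j=\zeta_n-\zeta_{n+j}$ for even $j$ and $\delta_j=\zeta_n+\bar\zeta_{n+j}$ for odd $j$. Then
$$\dot{\bar\zeta}_n=-i\sum_{j\ne0}\frac{(-1)^j}{b_j+\delta_j}.\tag{2.1}$$
This is $\dot\zeta=2i\partial_{\bar\zeta}H$ for the formal energy $H=\frac12\sum_{n,\,j\neq0}(-1)^j\log|b_j+\delta_j|$.

Write $\kappa=\pi h/2$, and $\theta=\frac\pi2(1-s)$ for $\theta\in(0,\pi)$. Let $\Sigma_l(\theta)=\sum_{j\text{ odd}}e^{ij\theta}b_j^{-l}$. Elementary Fourier series give
$$\Sigma_1=\tfrac\pi2e^{\kappa s}\operatorname{sech}\kappa,\qquad \Sigma_{l+1}=-l^{-1}\partial_h\Sigma_l,\qquad \Sigma_l(-\theta)=-\Sigma_l(\pi-\theta).$$
Summing over even $j\ne0$, we also have
$$\sum\frac{1-\cos j\theta}{j^2}=\frac{\pi^2}8(1-s^2),\qquad \sum\frac{\sin j\theta}{j^3}=\frac{\pi^3}{48}s(1-s^2).$$
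For $\zeta_n=ue^{in\theta}+\bar ve^{-in\theta}$, the linearization of (2.1) is therefore
$$\frac d{dt}\binom uv=-\frac{i\pi^2}8\begin{pmatrix}B+G&A\\-A&B-G\end{pmatrix}\binom uv,\tag{2.2}$$
where
$$\begin{aligned}
A&=2\operatorname{sech}^2\kappa-1+s^2,\\
B&=2\operatorname{sech}\kappa\,(\tanh\kappa\cosh\kappa s-s\sinh\kappa s),\\
G&=2\operatorname{sech}\kappa\,(s\cosh\kappa s-\tanh\kappa\sinh\kappa s).
\end{aligned}$$
The real and imaginary parts of $d=\mathcal Dz$ have amplitudes $e^{i\theta/2}\big((u-v)\sin\frac\theta2,\ (u+v)\cos\frac\theta2\big)$. In these variables the symbol is $-iM^0$, with
$$M^0(\theta,h)=\frac{\pi^2}8\begin{pmatrix}B&(G+A)\tan\frac\theta2\\(G-A)\cot\frac\theta2&B\end{pmatrix}.$$
Its eigenvalues are $\frac{\pi^2}8(B\pm S)$, where $S=\sqrt{G^2-A^2}$.

**Lemma 3.**

(i) $M^0$ is smooth on $[0,\pi]\times[0,h_1]$. The Hessian form of $H$ at $0$ is bounded by $C\|\mathcal Dz\|_{\ell^2}^2$.

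(ii) If $h\neq h_0$, then $M^0(\pi/2,h)$ has nonreal eigenvalues.

(iii) At $h=h_0$, both $M^0_{12}$ and $M^0_{21}$ are comparable to $(\frac\pi2-\theta)\sin\theta$, and $|B\pm S|\le1.4$. The map $(\theta,h)\mapsto(M^0_{12},M^0_{21})$ has invertible derivative at $(\frac\pi2,h_0)$.

*Proof.* Direct differentiation shows that $G\mp A$ vanishes to second order at $s=\pm1$. Also $B(\pm1)=0$. The Hessian has symbol proportional to
$$(G-A)|u-v|^2+(G+A)|u+v|^2+2B\operatorname{Re}\big((u-v)\overline{(u+v)}\big).$$
This proves (i). For (ii), at $s=0$ we have $G=0$ and $A\ne0$.

At $h_0$ we have $\kappa=\log(1+\sqrt2)$ and
$$A=s^2,\qquad B=\cosh\kappa s-\sqrt2\,s\sinh\kappa s,\qquad G=\sqrt2\,s\cosh\kappa s-\sinh\kappa s.$$
Write $G-A=s\phi(s)$. The Taylor series shows that $\phi''>0$. Moreover $\phi(1)=\phi'(1)=0$ and $\phi(0)<0.54$. Thus $\phi$ decreases on $[0,1]$, is comparable to $(1-s)^2$, and is at most $0.54(1-s)$. Since $G$ is odd and $A$ is even, this gives the claim about the off-diagonal entries.

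It also gives $S^2\le1.08s^2(1-|s|)\le0.16$. The even function $B$ decreases from $1$ to $0$ on $[0,1]$. Finally, at $(s,h)=(0,h_0)$ we have $G_h=A_s=0$ and $G_sA_h\ne0$. ∎

Now fix $h=h_0$. Let $I$ be the interval of $\theta$ corresponding to $s\in[0.54,0.55]$. The wave number $2\theta$ corresponds to $s'=2s-1\in[0.08,0.10]$. Consider the simple eigenvalues
$$\sigma_1=\tfrac{\pi^2}8(B-S)(s)\ \text{ at }\theta,\qquad \sigma_2=\tfrac{\pi^2}8(B+S)(s')\ \text{ at }2\theta.$$
Superpose the two waves, with real eigenvectors and complex amplitudes $\alpha,\beta$. The quadratic terms of (2.1), projected spectrally onto these waves, have the form
$$\dot\alpha=ic_1\bar\alpha\beta,\qquad\dot\beta=ic_2\alpha^2.\tag{2.3}$$

**Lemma 4.** The function $2\sigma_1-\sigma_2$ has opposite signs at the endpoints of $I$. Throughout $I$, we have $\sigma_2>0.99\,\pi^2/8$, and $c_1,c_2$ are real with $c_1c_2<0$.

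*Proof.* Put $\gamma=A/(G+S)$ and $p(s)=e^{-\kappa s}s(s+\sqrt2)/(2\sqrt2)$. The following values of these elementary functions are correct to within $10^{-4}$.

| $s$ | $B$ | $S$ | $\gamma$ | $p(s)$ | $p(-s)$ |
|---|---|---|---|---|---|
| 0.08 | 0.9945 | 0.0424 | 0.0751 | 0.0394 | −0.0405 |
| 0.10 | 0.9914 | 0.0528 | 0.0939 | 0.0490 | −0.0507 |
| 0.54 | 0.7381 | 0.2072 | 0.5162 | 0.2318 | −0.2686 |
| 0.55 | 0.7278 | 0.2079 | 0.5262 | 0.2352 | −0.2729 |

In units of $\pi^2/8$, the function $2\sigma_1-\sigma_2$ exceeds $0.02$ at $s=0.54$ and is below $-0.003$ at $s=0.55$. Also $B(s')>0.99$.

With $\gamma_1=\gamma(s)$ and $\gamma_2=\gamma(s')$, the eigenvectors of (2.2) are $(-\gamma_1,1)$ and $(1,-\gamma_2)$. Left eigenvectors are obtained by changing the sign of the second entry.

The quadratic part of (2.1) is $-i\sum(-1)^j\delta_j^2b_j^{-3}$. A wave with real amplitudes $(u,v)$ thus contributes $-iT(u,v,\theta)$ to $\dot v$, and $iT(v,u,-\theta)$ to $\dot u$, at wave number $2\theta$. Here
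$$T(u,v,\pm\theta)=\pm\tfrac{\pi^3}8s(1-s)^2u^2-u^2\Sigma_3(0)-2uv\Sigma_3(\pm\theta)-v^2\Sigma_3(\pm2\theta).$$
Since $\Sigma_3(\pm\theta)=\pm\frac{\pi^3}8p(\mp s)$, projection gives
$$(1-\gamma_2^2)c_2=T_0:=\tfrac{\pi^3}8(T_--\gamma_2T_+),$$
where
$$\begin{aligned}
T_-&=p(1)-s(1-s)^2-2\gamma_1p(s)+\gamma_1^2p(s'),\\
T_+&=\gamma_1^2\big(p(1)+s(1-s)^2\big)+2\gamma_1p(-s)-p(-s').
\end{aligned}$$
The function $\gamma$ increases on $(0,1)$, because $G/A=1+\phi/s$ decreases. The function $p$ increases on $[-0.55,0.55]$, and $p(1)=1/(2\sqrt2)$. Hence, on all of $I$,
$$\begin{aligned}
T_-&\ge0.3535-0.1143-2(0.5263)(0.2353)+(0.516)^2(0.0393)>0,\\
T_+&\le(0.5263)^2(0.4679)-2(0.516)(0.268)+0.051<-0.09.
\end{aligned}$$
So $T_0>0$.

Let $H_3$ be the mean cubic energy per vortex of the superposition. Hamilton's equations, projected onto the two waves, read
$$(\gamma_1^2-1)\dot\alpha=2i\partial_{\bar\alpha}H_3,\qquad(1-\gamma_2^2)\dot\beta=2i\partial_{\bar\beta}H_3.$$
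Only $\alpha^2\bar\beta$ and its conjugate survive averaging, so the second equation gives $H_3=T_0\operatorname{Re}(\alpha^2\bar\beta)$. The first then gives $c_1=2T_0/(\gamma_1^2-1)<0$. ∎

Passing to $d=\mathcal Dz$ shifts the spatial phase by $\theta/2$ and rescales $\alpha,\beta$ by real factors. So Lemma 4 also holds for real eigenvectors of $M^0$.

## 3. The slow manifold

### One core

Let $\Omega_0(\rho)=\mu(\{|y|<\rho\})/\rho^2>0$. For $q\in L^2(m)$ with zero angular means, put
$$Q_0(q)=\int\Omega_0q^2\,dm+\iint\log|y-y'|\,q(y)q(y')\,dm\,dm .$$

**Lemma 5** (compare [12]). The form $Q_0$ is nonnegative and vanishes exactly on linear functions. It is coercive on $\{\int yq\,dm=0\}$.

*Proof.* On angular mode $l\ge1$, the logarithmic kernel is a fixed negative multiple of $l^{-1}(\rho_</\rho_>)^l$, where $\rho_<$ and $\rho_>$ are the smaller and larger of $|y|,|y'|$. Differentiating $\log*\omega_0$ gives $\Omega_0y+\log*(ym)=0$.

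Schur's test with the positive function $\rho$ now gives $Q_0\ge0$ on mode $1$, with equality only for linear functions. Comparing kernels gives $Q_0\ge(1-1/l)\int\Omega_0q^2dm$ on mode $l$. The integral operator is Hilbert–Schmidt, so coercivity follows. ∎

Let $Y=H^{k+5}(\mathbb B;\mathbb C)$. Let $\Pi$ be the projection onto the angular mode $e^{i\vartheta}$, that is, onto functions $a(\rho)y$. Here $a(\rho)$ is the mean of $\partial(ay)$ over the disc of radius $\rho$. So $ay\in Y$ implies $a\in H^{k+4}$ and $\rho\nabla^{k+5}a\in L^2$. By Leibniz's rule, such $a$ are multipliers of $\{g\in Y:g(0)=0\}$, and they form a Banach algebra.

The symmetric form
$$J[f,g](\rho)=\frac1{2\pi\rho^2}\int_0^{2\pi}\operatorname{Im}(\bar g\,\partial_\vartheta f)\,d\vartheta$$
maps $Y\times Y$ boundedly into this algebra. Indeed, $J[f,f]$ is the mean of $\det Df$ over the disc of radius $\rho$. Hence $yJ[f,f]$ is $2\nabla\Delta^{-1}$ applied to the angular mean of $\det Df$.

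Set
$$Y_0=\Big\{f\in Y:\Pi f=0,\ \int f\,d\mu=0\Big\},\qquad Y_1=\{f\in Y_0:\partial_\vartheta f\in Y\}.$$
For small $f\in Y_1$, put
$$\Phi=\sqrt{1-J[f,f]}\;y+f .$$
Then $\int\Phi\,d\mu=0$, and $\Phi$ preserves the area of every concentric disc.

The self-induced velocity is $\mathcal S(\Phi)=i\bar v$, where $v(y)=\int d\mu(y')/(\Phi(y)-\Phi(y'))$. It is analytic in $\Phi$ near the identity, in every $H^l(\mathbb B)$ with $l\ge3$. To see this, extend $\Phi-y$ linearly to a compactly supported function. The chain rule gives
$$\partial\Phi\,\bar\partial v-\bar\partial\Phi\,\partial v=\pi\omega_0 .$$
Solve this Beltrami equation by its Neumann series. The series converges in piecewise $H^{l-1}$ by the transmission estimates. Antisymmetry gives $\int\mathcal S\,d\mu=0$.

**Lemma 6.** The operator $\mathcal L=\mathcal S'(\mathrm{id})-\Omega_0\partial_\vartheta$ is an isomorphism $Y_1\to Y_0$.

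*Proof.* First drop the constraint $\int f\,d\mu=0$ from both spaces. With $\mathcal K=i\nabla\log*$,
$$\mathcal Lf=-\mathcal Bf-\mathcal K(\omega_0\operatorname{div}f)+\mathcal K((y\cdot f)m),$$
where $\mathcal B$ is the Lie bracket
$$\mathcal Bf=[i\Omega_0y,f]=\Omega_0(\partial_\vartheta-i)f-iy\rho^{-1}\Omega_0'\,(y\cdot f).$$
The first term of $\mathcal B$ is invertible on $\ker\Pi$. The second commutes with it and has square zero. So $\mathcal B$ is invertible.

Since $\operatorname{div}\mathcal Bf=\Omega_0\partial_\vartheta\operatorname{div}f$, the operator $\mathcal B^{-1}\mathcal K\omega_0\operatorname{div}$ also has square zero. The last term of $\mathcal L$ maps into $H^{k+6}$, so it is compact. Thus $\mathcal L$ is Fredholm of index zero.

If $\mathcal Lf=0$, taking the divergence gives $\operatorname{div}f=0$. Taking the radial component then gives $Q_0(y\cdot f)=0$. Constants lie in the kernel, and by Lemma 5 we may subtract one so that $(y\cdot f)m=0$. Then $\mathcal Bf=0$.

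So the kernel consists of the constants. The range lies in $\{\int\cdot\,d\mu=0\}$, and equals it by the index count. ∎

### The lattice

A *lattice series* is a map of Banach-space-valued sequences of the form
$$\mathcal G(u)_n=\sum_{p\ge0}\sum_{\mathbf j\in\mathbb Z^p}\mathcal G_{\mathbf j}(u_{n+j_1},\dots,u_{n+j_p}),\qquad
\|\mathcal G\|=\sum_{p,\mathbf j}r_1^p\|\mathcal G_{\mathbf j}\|<\infty .$$
The kernels are real-multilinear and symmetrized, and $r_1>0$ is small and fixed. Lattice series obey the usual composition estimates for power series. They act analytically on a ball of $\ell^\infty$, and their derivatives are bounded on $\ell^2$.

Write $X_n=z_n+\varepsilon\Phi_n$ and $d=\mathcal Dz$. Then $\mathcal U_n=\varepsilon^{-1}\mathcal S(\Phi_n)+E_n$, where
$$\bar E_n=\overline{V_{0,n}}+i\varepsilon\Phi_n\sum_{j\ne0}(-1)^jR_j^{-2}+\sum_{j\ne0}O(\varepsilon^2|j|^{-3}).\tag{3.1}$$
The difference $R_j-a_j$ is a sum of $|j|$ shifts of $\pm d$ or $\pm\bar d$. Pairing consecutive terms in $V_0$ produces terms of order $j^{-2}$. Hence $V_0$ and $E$ are lattice series in $(d,f)$.

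Define
$$V=\int E\,d\mu,\qquad \mathcal W=\mathcal S+\varepsilon(E-V),\qquad
\Omega=\frac{\operatorname{Im}(\Pi\mathcal W/y)}{\sqrt{1-J[f,f]}},\qquad \mathcal F=(1-\Pi)\mathcal W-\Omega\partial_\vartheta f .$$
As lattice series, $V=V_0+O(\varepsilon^2)$ and $\mathcal F=\mathcal Lf+O(f^2)+O(\varepsilon^2)$. The mean value property gives $V(d,0)=V_0(d)$. If $\dot z=V$, the residual of (1.1) is $\varepsilon^{-1}\mathcal R$, where
$$\mathcal R=\varepsilon^2\partial_t\Phi+\Omega\partial_\vartheta\Phi-\mathcal W.$$

**Proposition 7.** Let $K=\lfloor1/\varepsilon\rfloor$. There is a $Y_1$-valued lattice series $f=\Gamma(d)$, of norm $O(\varepsilon^2)$, with the following properties. Put $V_\varepsilon(d)=V(d,\Gamma(d))$ and $F=\mathcal DV_\varepsilon$.

(i) There is a fixed $r_0\in(0,\frac12)$ such that, along solutions of $\dot d=F(d)$ with $\|d\|_\infty\le r_0$,
$$\|\mathcal R\|_{\ell^\infty Y}+\|\det D\Phi-1\|_{\ell^\infty H^{k+4}}\le C\|d\|_\infty^{K/2}.$$

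(ii) $F=\mathcal DV_0+O(\varepsilon^4)$, and $F_{-\mathbf j}=-F_{\mathbf j}$. In particular $F(0)=0$, and all multilinear Fourier symbols of $F$ are purely imaginary.

(iii) Write the symbol of $F'(0)$ as $-iM(\theta,h)$. Then $M$ is real and vanishes at $\theta=0,\pi$. Both $M-M^0$ and $\partial_h(M-M^0)$ are $O(\varepsilon^2)$ in $C^1([0,\pi])$.

Taking $d=0$ gives the street.

*Proof.* Let $\Gamma_{\le K}$ be the truncation of $\Gamma$ at degree $K$. We solve
$$\mathcal F(d,\Gamma(d))=\varepsilon^2\,\Gamma_{\le K}'(d)\,\mathcal DV(d,\Gamma(d)).\tag{3.2}$$
Differentiating a truncated series costs a factor $K/r_1$. After inverting $\mathcal L$, equation (3.2) is therefore a contraction on a ball $\|\Gamma\|\le C\varepsilon^2$, with Lipschitz constant $O(\varepsilon^2K)$.

The reflection $X_n(y)\mapsto-\overline{X_{-n}(-\bar y)}$ reverses time in (1.1), sends $d_n$ to $d_{-n-1}$, and preserves (3.2). Uniqueness gives the oddness in (ii). The $O(\varepsilon^4)$ bound follows from $V(d,0)=V_0(d)$.

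For (i), we have $(1-\Pi)\mathcal R=\varepsilon^2(\Gamma-\Gamma_{\le K})'F$. This is $O((2\|d\|_\infty/r_1)^{K+1})$. By the choice of $\Omega$, the function $\Pi\mathcal R/y$ is real. Also $J[\Phi,\mathcal R]=0$, because enclosed areas are constant and the velocity is divergence free. These two facts give the same bound for $\Pi\mathcal R$.

Next, $\mathcal J=\det D\Phi-1$ is a lattice series of bounded norm with zero angular means. Liouville's formula gives
$$\Omega\partial_\vartheta\mathcal J+\varepsilon^2\mathcal J'F=O(\|d\|_\infty^{K+1}).$$
Suppose its lowest nonzero term $\mathcal J_p$ had degree $p\le K$. Inverting $\partial_\vartheta$ would give $\|\mathcal J_p\|\le C\varepsilon^2K\|\mathcal J_p\|$, which is impossible. This proves (i), with $r_0=(r_1/2)^2$.

For (iii), $M$ is odd and $2\pi$-periodic, so it vanishes at $0$ and $\pi$. The value $\Gamma(0)$ solves $\mathcal F(0,\Gamma(0))=0$ and is smooth in $h$.

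By (3.1), the derivatives at the street of $V-V_0$ and of $\varepsilon(E-V)$ have convolution kernels $O(\varepsilon^2(1+|l|)^{-3})$. For the middle term of (3.1) this uses $\sum_{j>l}(-1)^ja_j^{-3}=O(l^{-3})$. Their symbols are thus $O(\varepsilon^2)$ in $C^1$, as are their $h$-derivatives.

The linear part of (3.2) is the symbol equation
$$\hat{\mathcal F}_d+\hat{\mathcal F}_f\hat\Gamma=\varepsilon^2\hat\Gamma\,\hat{\mathcal D}(\hat V_d+\hat V_f\hat\Gamma).$$
By Lemma 3(i), it can be solved by contraction in $C^1([0,\pi])$, smoothly in $h$. Pointwise uniqueness identifies the solution with the symbol of $\Gamma'(0)$. This gives (iii). ∎

## 4. The linearized Euler equations

Let $X=z+\varepsilon\Phi$ lie on the slow manifold, with $\dot z=V_\varepsilon(d)$. Linearize (1.1) about $X$, keeping $\Omega$ fixed:
$$\partial_t\xi+\varepsilon^{-2}\Omega\partial_\vartheta\xi=\mathcal U'(X)\xi.\tag{4.1}$$
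Write $\xi=e+\varepsilon D\Phi\,\eta$, with $e=\int\xi\,d\mu$. To first order, the vorticity changes as if $X$ were translated by $e$ and $\mu$ were replaced by $\mu+w$, where
$$w=-\operatorname{div}(\omega_0\eta)=(y\cdot\eta)m-\omega_0\operatorname{div}\eta,\qquad \int w=0,\quad\int\Phi\,w=0.$$
Under this change $(e,w)$, let $ig_n$ be the variation of $\int E_n\,d\mu$. Let $\chi_n$ be the variation, modulo constants, of
$$\sum_j(-1)^j\int\log|a_j+X_n(y)-\mathsf c^jX_{n+j}(y')|\,d\mu(y').$$
The map $(e,w)\mapsto(g,\chi)$ is symmetric, since it is the Hessian of the pair interaction energy.

In a core, $\mathcal U'(X)\xi=Du\,\xi+\delta u$, where $u$ is the velocity field and $\delta u$ its variation. The field $Du\,e+\delta u-ig$ has a stream function whose composition with $X$ is $\chi-\varepsilon g\cdot\Phi$. Differentiate the equation for $X$ in $y$ and substitute into (4.1). This gives
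$$\dot e=ig,\qquad
\varepsilon^2\partial_t\eta+[i\Omega y,\eta]=\frac{i\nabla(\chi-\varepsilon g\cdot\Phi)}{\det D\Phi}-(D\Phi)^{-1}D\mathcal R\,\eta.\tag{4.2}$$

For $W=(e,q)$, where $q$ has zero angular means, take $w=qm$ and define
$$L(d)W=\big(ig,\ -\varepsilon^{-2}\partial_\vartheta(\Omega q+\chi-\varepsilon g\cdot\Phi)\big).$$
A star will denote values at $d=0$. By (4.2), isovortical perturbations of the street satisfy $\dot W=L_*W$. They lie in
$$\mathcal X=\Big\{W:\int\Phi_*q_n\,dm=0\text{ for all }n\Big\}.$$
Every smooth element of $\mathcal X$ arises in this way, from $\eta=-i\nabla\partial_\vartheta^{-1}q$. So $L_*$ preserves this constraint.

Split $\chi=\chi^{\rm self}+\chi^{\rm ext}$, according to $j=0$ or $j\ne0$.

**Lemma 8.** Modulo constants, $\|\chi^{\rm ext}\|_{\ell^2C^1}\le C\varepsilon\|W\|$. Also $\|g\|_{\ell^2}+\|\partial_\vartheta\chi\|_{\ell^2L^2(m)}\le C\|W\|$. With $\tilde\Omega=\varepsilon^{-2}(\Omega-\Omega_*)=O(\|d\|_\infty)$,
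$$L(d)W=L_*W-(0,\tilde\Omega\partial_\vartheta q)+O(\|d\|_\infty\|W\|).$$

*Proof.* By (3.1) and $\int w=0$, both $ig$ and the variation $\delta E$ equal $V_0'(d)\mathcal De+O(\varepsilon\|W\|)$. Also $\nabla\chi^{\rm ext}=\varepsilon D\Phi^T(-i\,\delta E)$. This bounds $g$ and $\chi^{\rm ext}$. It also shows that $W\mapsto\nabla(\chi^{\rm ext}-\varepsilon g\cdot\Phi)$ has norm $O(\varepsilon^2)$. By analyticity, its Lipschitz constant in $d$ is $O(\varepsilon^2)$ too.

The operator $q\mapsto\partial_\vartheta\log*(qm)$ is bounded on $L^2(m)$, by the mode kernels in Lemma 5. The rest of $\partial_\vartheta\chi^{\rm self}$ has kernel
$$\partial_\vartheta\log\frac{|\Phi(y)-\Phi(y')|}{|y-y'|}.$$
A change of $\Phi$ of size $\delta$ in $C^2$ changes this kernel by $O(\delta/|y-y'|)$, and by $O(\delta)$ when both points lie on $\partial\mathbb B$. Such kernels have norm $O(\delta)$ on $L^2(m)$. Between the disc and its boundary, this follows from Cauchy–Schwarz with the exponent split as $\frac34+\frac14$.

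Finally, $\Phi-\Phi_*$ and $\Omega-\Omega_*$ are $O(\varepsilon^2\|d\|_\infty)$. ∎

### Energy and slow coordinates

At the street, define
$$\mathcal H(W,W')=\sum_n\Big(g_n\cdot e_n'+\int(\Omega_*q_n+\chi_n)q_n'\,dm\Big),$$
$$\varpi(W,W')=\sum_n\Big(ie_n\cdot e_n'+\varepsilon^2\int(\partial_\vartheta^{-1}q_n)q_n'\,dm\Big).$$
The form $\mathcal H$ is symmetric and $\varpi$ is antisymmetric. For $W'\in\mathcal X$, substitution gives $\varpi(L_*W,W')=-\mathcal H(W,W')$. Hence the linearized flow conserves both forms on $\mathcal X$.

The part of $\mathcal H$ quadratic in $e$ differs from the point-vortex Hessian by at most
$$C\varepsilon^2\sum_{n,\,j\ne0}j^{-4}|e_n-\mathsf c^je_{n+j}|^2\le C\varepsilon^2\|\mathcal De\|^2.$$
Lemmas 3(i), 5 and 8 therefore show that $\mathcal H$ is bounded in the norm $\|W\|$, and that
$$\mathcal H(W,W)\ge c\|q\|^2-C\|\mathcal De\|^2\qquad(W\in\mathcal X).\tag{4.3}$$

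The tangent space of the slow manifold at the street defines a shift-invariant map $\mathcal Ee=(e,O(\varepsilon^2)\mathcal De)\in\mathcal X$. By Proposition 7(i), these displacements are isovortical and solve the linearized equations exactly. The variation of $\Omega$ only adds an angular field to (4.2), which does not affect $q$. Thus
$$L_*\mathcal E=\mathcal E\mathcal M,\qquad\mathcal M=V_\varepsilon'(0)\mathcal D.\tag{4.4}$$

The form $\varpi(\mathcal Ee,\mathcal Ee')$ is an $O(\varepsilon^2)$ perturbation of $\sum ie_n\cdot e_n'$ on $\ell^2$. So for each $W$ there is a unique $\tilde e$ such that $\varpi(W-\mathcal E\tilde e,\mathcal Ee')=0$ for all $e'$. Put $\tilde d=\mathcal D\tilde e$. Then
$$\|\tilde d-\mathcal De\|\le C\varepsilon^2\big(\|\mathcal De\|+\|\partial_\vartheta^{-1}q\|\big).\tag{4.5}$$
By (4.4) and conservation of $\varpi$, solutions of $\dot W=L_*W$ in $\mathcal X$ satisfy $\partial_t\tilde d=F'(0)\tilde d$.

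### Proof of Theorem 1

By Lemma 3(iii) and Proposition 7, the map $(M_{12},M_{21})$ has a unique zero $(\theta_*,h_*)$ near $(\frac\pi2,h_0)$, at distance $O(\varepsilon^4)$. At $h=h_*$, both entries vanish at $0,\theta_*,\pi$. By $C^1$ closeness, both are comparable to $(\theta_*-\theta)\sin\theta$. Hence
$$|d|_*^2=\int_{-\pi}^{\pi}\Big(\frac{M_{21}}{M_{12}}(\theta,h_*)\,|\hat d_1|^2+|\hat d_2|^2\Big)d\theta$$
is equivalent to the squared $\ell^2$ norm, and $M(\theta,h_*)$ is symmetric for it.

Put $\lambda=|h-h_*|$. Proposition 7(iii) gives
$$M(\theta,h)-M(\theta,h_*)=O(\lambda|\sin\theta|).\tag{4.6}$$
For a large fixed $C_1$, let $\mathcal Q(W)=\mathcal H(W,W)+C_1|\tilde d|_*^2$. By (4.3), (4.5) and (4.6), on $\mathcal X$ we have
$$\mathcal Q(W)\asymp\|W\|^2,\qquad |\mathcal Q'(W)L_*W|\le C\lambda\,\mathcal Q(W).\tag{4.7}$$
This proves (a).

For (b), by (4.4) it suffices to find an eigenvalue of $M$ with imaginary part at least $c\lambda$. Away from $h_0$, Lemma 3(ii) provides one.

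Near $(\frac\pi2,h_0)$, we use that $\mathcal M$ preserves $\varpi(\mathcal E\cdot,\mathcal E\cdot)$. In the variables $\hat d$, this says that $\Xi M$ is Hermitian, for a Hermitian matrix
$$\Xi=\begin{pmatrix}0&1\\1&0\end{pmatrix}+O(\varepsilon^2).$$
Since $M$ is real, taking real parts gives
$$|M_{11}-M_{22}|\le C\varepsilon^2(|M_{12}|+|M_{21}|).$$
By the intermediate value theorem, choose $\theta$ near $\pi/2$ with $M_{12}=-M_{21}$. The map $(M_{12},M_{21})$ is locally bi-Lipschitz, so $|M_{12}|\ge c\lambda$. The discriminant $(M_{11}-M_{22})^2+4M_{12}M_{21}$ is then at most $-c\lambda^2$. ∎

## 5. Shadowing for infinite time

**Proposition 9.** Let $z$ solve $\dot z=V_\varepsilon(\mathcal Dz)$ on $(-\infty,0]$ or on $[t_1,0]$. Let $X$ be the corresponding trajectory on the slow manifold. Suppose $\|\mathcal Dz(t)\|_\infty\le r(t)\le r_0$, where $r$ is positive and nondecreasing, and
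$$(1+|t|)\,r(t)\le\Lambda,\qquad\int_t^0(\lambda+r)\le\Lambda|\log r(t)|.\tag{5.1}$$
If $\varepsilon<\varepsilon_0(\Lambda)$, there is an exact solution $X+\xi$ of (1.1) with $\|\xi(t)\|_{\ell^\infty H^k}\le(\varepsilon r(t))^2$. It is periodic in $n$ if $z$ is.

*Proof.* Put $\mathfrak r=\varepsilon r$. In this proof constants may depend on $\Lambda$. Since $K=\lfloor1/\varepsilon\rfloor$, the errors in Proposition 7(i) are at most $\mathfrak r^N$ for any prescribed $N$, once $\varepsilon$ is small. We choose $N$ last.

The operator $\mathcal U'(X)$ has matrix entries $O(\varepsilon^{-2}(1+|n-n'|)^{-2})$ on $H^k$. The transport part of (4.1) is an explicit rotation. So (4.1) has a propagator $\mathbf P(t,s)$ on $\ell^2H^k$ and on $\ell^\infty H^k$, given by its Dyson series. We claim that on both spaces
$$\|\mathbf P(t,s)\|\le\mathfrak r(s)^{-C_0}\qquad(s\le t\le0),\tag{5.2}$$
with $C_0$ independent of $\varepsilon$ and $N$.

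Let $\xi$ solve (4.1) in $\ell^2H^k$. Call a quantity *controlled* if at time $t$ it is at most
$$\mathfrak r(s)^{-C}\|\xi(s)\|+\int_s^t\mathfrak r(\tau)^{N-C}\|\xi(\tau)\|\,d\tau,$$
with $C$ independent of $N$. By (5.1), each of $\varepsilon^{-1}$, $1+|\tau|$ and $\exp\int_\tau^0(\lambda+r)$ is at most $\mathfrak r(\tau)^{-C}$. So Duhamel integration with these losses preserves control.

*Step 1: energy.* Take the divergence of (4.2). It shows that $\operatorname{div}\eta$ is transported by a rotation with radius-dependent angle, up to a forcing $O(\mathfrak r^{N-C}\|\xi\|)$. Such rotations increase Sobolev norms by at most $C(1+\varepsilon^{-2}|t-s|)^C$. Hence $\|\operatorname{div}\eta\|_{\ell^2H^{k-1}}$ is controlled. By the divergence theorem, so is the angular mean of $y\cdot\eta$.

Let $q$ be $y\cdot\eta$ minus its angular mean. Subtract from each $q_n$ a linear function of $y$ to obtain $W^\flat=(e,q^\flat)\in\mathcal X$. This is possible because $\int\Phi_*\otimes y\,dm=\mathrm{Id}+O(\varepsilon^2)$.

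Since $\int\Phi w=0$, the subtracted functions have size $O(\varepsilon^2r\|q\|+\|\operatorname{div}\eta\|)$. On linear functions $L_*$ has norm $O(\varepsilon^{-2})$. So (4.2) and Lemma 8 give
$$\dot W^\flat=L_*W^\flat-(0,\tilde\Omega\partial_\vartheta q^\flat)+O\big(r\|W^\flat\|+\varepsilon^{-C}\|\operatorname{div}\eta\|+\mathfrak r^{N-C}\|\xi\|\big).$$

The transport term contributes only $O(r\|W^\flat\|^2)$ to the derivative of $\mathcal Q$. Indeed, $\int\Omega_*\tilde\Omega\,q^\flat\partial_\vartheta q^\flat\,dm=0$. In the term containing $\chi$ we integrate by parts and use Lemma 8. For $\tilde d$ we use (4.5).

By (4.7) and Gronwall's inequality, $\|W^\flat\|$ is controlled. Hence so are $\|q\|$, $\|g\|$ and $\|e\|$.

*Step 2: regularity.* Write $w^{\rm in}$ for the interior density of $w$. By Step 1 it is controlled in $\ell^2L^2$, and $\nabla(\chi^{\rm ext}-\varepsilon g\cdot\Phi)$ is controlled in $\ell^2H^k$. Suppose $w^{\rm in}$ is controlled in $\ell^2H^l$, where $0\le l\le k-1$.

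On $\partial\mathbb B$, the radial component of (4.2) has the form
$$\varepsilon^2\dot q+\partial_\vartheta\big(\Omega q+\omega_0(1)\log*_{\partial\mathbb B}\,q\big)=\text{forcing}.$$
The spatial operator is a skew-adjoint Fourier multiplier. The forcing is controlled in $\ell^2H^{l+1/2}(\partial\mathbb B)$. For the contribution of $w^{\rm in}$, this is the transmission estimate. The remaining boundary contribution has kernel $\log(|\Phi(y)-\Phi(y')|/|y-y'|)$, which is $C^{k+1}$ on $\partial\mathbb B\times\partial\mathbb B$.

Hence $q|_{\partial\mathbb B}$ is controlled in $\ell^2H^{l+1/2}$. The transmission estimates then control $\nabla\chi$ in $\ell^2H^{l+1}$. Integrating (4.2) along the rotation controls $\eta$ in $\ell^2H^{l+1}$. If $l+1\le k-1$, this controls $w^{\rm in}$ in $\ell^2H^{l+1}$.

By induction, $\|\xi\|_{\ell^2H^k}$ is controlled. For large $N$ we have $\int\mathfrak r^{N-C}\le\frac12$, so the integral term can be absorbed. This proves (5.2) on $\ell^2H^k$.

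*Step 3: bounded sequences.* Fix $n_0$ and let $p_n=(1+|n-n_0|)^{3/4}$. Since $|p_n-p_{n'}|\le|n-n'|^{3/4}$, the commutator $[\mathcal U',p]$ has norm $O(\varepsilon^{-2})$ on $\ell^2H^k$. By Duhamel's formula, $[\mathbf P,p]$ has norm at most $\mathfrak r(s)^{-C}$.

For finitely supported $x$, evaluate
$$\mathbf Px=p\,\mathbf P(p^{-1}x)+[\mathbf P,p]\,p^{-1}x$$
at $n_0$. Since $p^{-1}\in\ell^2$, this gives (5.2) in $\ell^\infty H^k$, after increasing $C_0$. The bound extends to bounded $x$ because the Dyson series has summable rows.

*Step 4: correction.* Put $\mathcal N(\xi)=\mathcal U(X+\xi)-\mathcal U(X)-\mathcal U'(X)\xi$. For $\|\xi\|_{\ell^\infty H^k}\le c\varepsilon$, analyticity gives $\|\mathcal N'(\xi)\|\le C\varepsilon^{-3}\|\xi\|$. We solve
$$\xi(t)=\int^t\mathbf P(t,s)\big(\mathcal N(\xi)-\varepsilon^{-1}\mathcal R\big)(s)\,ds,$$
integrating from the left endpoint of the time interval.

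By (5.1), $\int^t\mathfrak r^{a+2}\le\varepsilon^2\Lambda^2\mathfrak r(t)^a$ for $a\ge0$. So for $N\ge2C_0+20$ the right side is a contraction on the ball $\|\xi(t)\|\le\mathfrak r(t)^{C_0+10}$. Uniqueness of the fixed point gives the periodicity statement. ∎

## 6. Proof of Theorem 2

We look for solutions of $\dot d=F(d)$ of the form $d_n(t)=d(t,n\theta)$. Here $d(t,\cdot)$ lies in the Wiener algebra $\mathbb A$ of absolutely convergent Fourier series in $\varphi\in\mathbb R/2\pi\mathbb Z$. The lattice shift acts on $\mathbb A$ as translation by $\theta$. So $F$ is analytic on a ball of $\mathbb A$, with bounds independent of $\varepsilon$ and $\theta$.

### The case $h=h_*$

The simple eigenvalues $\sigma_1,\sigma_2$ and the coefficients $c_1,c_2$ of Lemma 4 persist for $F$. They remain real by Proposition 7(ii). By the intermediate value theorem, there is $\theta\in I$ with $\sigma_2=2\sigma_1=:2\sigma$. At this $\theta$ we have $c_1c_2\le-c<0$.

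Consider $\mathcal A=-\sigma\partial_\varphi-F'(0)$. On harmonic $l$ it equals $i(M(l\theta)-l\sigma)$. This is uniformly invertible for $|l|\ge3$, because $3\sigma>1.47\,\pi^2/8$ while the spectral radius of $M$ is below $1.41\,\pi^2/8$. The kernel of $\mathcal A$ thus consists of the functions
$$v=v_0+(\alpha v_1e^{i\varphi}+\beta v_2e^{2i\varphi}+\text{c.c.}),\qquad v_0\in\mathbb R^2,\quad\alpha,\beta\in\mathbb C,$$
where $v_1,v_2$ are real eigenvectors. The eigenvalue zero is semisimple. Let $\Pi_0$ be its spectral projection.

Let $F_2$ be the quadratic part of $F$. For $v$ in the kernel, the mean of $F_2(v,v)$ is real. By Proposition 7(ii) it is also purely imaginary, so it vanishes. Hence on $\{v_0=0\}$ the equation $\dot v=\Pi_0F_2(v,v)$ is exactly (2.3). It has the solution $v=P_1/t$, where $P_1$ has amplitudes
$$\alpha_0=(-c_1c_2)^{-1/2},\qquad\beta_0=i/c_1.$$

After dividing the amplitudes by $\alpha_0,\beta_0$, system (2.3) becomes $\dot\alpha=-\bar\alpha\beta$, $\dot\beta=-\alpha^2$. It follows that $\mathcal C=2\Pi_0F_2(P_1,\cdot)$, acting on the kernel, has characteristic polynomial
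$$\mathsf p(x)=x^2(x^2-1)(x^2-4),$$
independently of $\varepsilon$.

We extend $P_1/t$ to a formal solution
$$d=\sum_{j\ge1}t^{-j}P_j(\varphi-\sigma t,\tau),\qquad\tau=\log|t|,$$
with each $P_j$ a trigonometric polynomial whose coefficients are polynomials in $\tau$. At order $t^{-2}$ the equation is $\mathcal AP_2=P_1+F_2(P_1,P_1)$. It is solvable and determines $(1-\Pi_0)P_2$. For $j\ge2$, the equation at order $t^{-j-1}$ is
$$\mathcal AP_{j+1}+(\partial_\tau-j)P_j-2F_2(P_1,P_j)=\text{terms in }P_1,\dots,P_{j-1}.$$
Its projection has the form $(\partial_\tau-j-\mathcal C)\Pi_0P_j=$ a known polynomial in $\tau$. Solve this using the adjugate matrix and a fixed right inverse of $\mathsf p(\partial_\tau-j)$ on polynomials. The complementary equation then determines $(1-\Pi_0)P_{j+1}$. At each order, all coefficients are bounded uniformly in $\varepsilon$.

Let $d^N$ be the sum of the first $N$ terms. For $t\le-t_0(N)$, its residual is $O(|t|^{-N})$, and $\|d^N\|_{\mathbb A}\le C/|t|$ with $C$ independent of $N$. The group $e^{tF'(0)}$ is uniformly bounded on $\mathbb A$, by the symmetrizer defining $|\cdot|_*$.

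Write Duhamel's formula from $-\infty$ for $d-d^N$. In the norm $\sup_t|t|^{N-1}\|\cdot\|_{\mathbb A}$, its Lipschitz constant is $C/(N-1)+o(1)$ as $t_0\to\infty$. Fix $N$ large and then $t_0$ large. We obtain an exact solution
$$d=t^{-1}P_1(\varphi-\sigma t)+O(|t|^{-3/2}),\qquad t\le-t_0,\tag{6.1}$$
uniformly in $\varepsilon$.

Since $P_1$ has mean zero and $\sigma\ne0$, the oscillatory integral in
$$z(t)=Ut+\int_{-\infty}^t\big(V_\varepsilon(d)-U\big)\,ds\tag{6.2}$$
converges. Then $z-Ut\to0$ in $\mathbb A$, and $\mathcal Dz=d$.

The second difference $z_{n+2}-2z_n+z_{n-2}$ is a finite convolution of $d$, whose symbol is invertible away from $\pi\mathbb Z$. At time $-t_0$ it therefore equals $t_0^{-1}$ times a sum of four waves, plus $O(t_0^{-3/2})$. The frequencies $\pm\theta,\pm2\theta$ are separated, and the amplitudes are bounded below. Inverting a Vandermonde matrix shows that its maximum over any four consecutive $n$ is at least $c/t_0$, once $t_0$ is large. Fix such a $t_0$, independently of $\varepsilon$.

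Translate time so that $-t_0$ becomes $0$, and translate space to retain $z-Ut\to0$. Then (5.1) holds with $\lambda=0$ and $r(t)=C/(t_0+|t|)$. Proposition 9 gives an Euler solution satisfying (1.2) and (1.3). Its Jacobian is transported and tends uniformly to $\varepsilon^2$ as $t\to-\infty$, so it equals $\varepsilon^2$.

### The case $h\ne h_*$

Let $\nu$ be the largest real part of an eigenvalue of $-iM(\theta,h)$, over all $\theta$. Choose $\theta\in(0,\pi)$ and an eigenvalue $\nu+i\nu'$ attaining it, with unit eigenvector $v$. By the proof of Theorem 1 and by (4.6),
$$c\lambda\le\nu\le C\lambda\sin\theta.$$
So $\theta$ stays away from $0$ and $\pi$.

In the inner product defining $|\cdot|_*$, every matrix $-iM$ has Hermitian part $O(\lambda)$. The off-diagonal entry of its Schur triangular form is therefore $O(\lambda)$. Thus, on $\mathbb A$ and for $t\ge0$,
$$\|e^{tF'(0)}\|\le C(1+\lambda t)e^{\nu t}\le Ce^{3\nu t/2}.$$
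For a small fixed $\delta$, contraction in Duhamel's formula from $-\infty$ gives a solution
$$d=\delta\lambda\operatorname{Re}\big(ve^{i\varphi+(\nu+i\nu')t}\big)+O(\delta^2\lambda e^{2\nu t}),\qquad t\le0.$$
Define $z$ by (6.2). The Vandermonde argument bounds the second differences at $t=0$ below by $c\delta\lambda$. Condition (5.1) holds with $r=C\delta\lambda e^{\nu t}$ and a uniform $\Lambda$. Proposition 9 again gives (1.2), (1.3) and the Jacobian identity.

### Periodic perturbations

In either case, choose $t_1$ so negative that $z(t_1,\cdot)-Ut_1$ is as small as desired in $\mathbb A$. Keep this initial function, and replace $\theta$ by a nearby $\theta'\in2\pi\mathbb Q$.

As $\theta'\to\theta$, the corresponding vector fields on $\mathbb A$ are uniformly Lipschitz and converge on compact sets. So their solutions converge uniformly on $[t_1,0]$. The sequences $z(t,n\theta')$ are periodic in $n$. Proposition 9 on $[t_1,0]$ gives the required periodic Euler solutions, after decreasing $c$. ∎
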